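# Non-flat fractal measures are $L^p$-improving

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Ahlfors–David regular measure of positive dimension on $\mathbb R$ is $L^p$-improving, which settles a problem recorded by Rossi and Shmerkin. The same holds for every compactly supported, uniformly non-flat measure on $\mathbb R^m$ and for its images under maps of finite type. A self-affine measure is $L^p$-improving if and only if it is not supported on a hyperplane. We also characterize, by a size condition, the measures that are $L^p$-improving uniformly at all scales and locations. The results give $L^2$-flattening at an exponential rate and answer questions of Algom–Khalil and Algom–Orponen.

## 1. Introduction

Measures are Borel probability measures unless stated otherwise, and $\hat\mu(\xi)=\int e^{-i\xi\cdot x}d\mu(x)$. Balls are closed, hyperplanes are affine, and $W^{(t)}$ is the closed $t$-neighbourhood of $W$.

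Let $\|\mu\|_{p\to q}$ be the norm of $f\mapsto\mu*f$ from $L^p(\mathbb R^d)$ to $L^q(\mathbb R^d)$. The measure $\mu$ is **$L^p$-improving** if $\|\mu\|_{p\to2}<\infty$ for some $1<p<2$. By interpolation it then maps every $L^p$, $1<p<\infty$, into some $L^q$ with $q>p$. Stein [St] asked for a description of these measures in terms of their size.

### Previous results

Polynomial Fourier decay implies the $L^p$-improving property. This covers smooth measures on manifolds of finite type (see [RiS]) and certain self-affine measures [LS, So].

Without Fourier decay, the known examples have special structure. Oberlin [Ob] treated the middle-third Cantor measure, and further arithmetic examples come from [BJJ, R1]. Christ [Ch] treated Cantor–Lebesgue measures with any constant ratio of dissection. Riesz products, some self-similar measures in cubes, and many Cantor and Markov measures are treated in [R2, Sz, DHR]. Hare [Ha] gave a Fourier-analytic characterization in terms of $\Lambda(p)$ sets.

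Recall three geometric conditions.

* $\mu$ is *Ahlfors $s$-regular* if $C^{-1}r^s\le\mu(B(x,r))\le Cr^s$ for $x\in\operatorname{supp}\mu$ and $0<r\le1$.
* A compactly supported $\mu$ on $\mathbb R$, not a point mass, is *uniformly perfect* if there are $D>1$ and $0<b<1$ such that $\mu(B(x,r))\le b\,\mu(B(x,Dr))$ whenever $\operatorname{supp}\mu\not\subset B(x,Dr)$. This includes all non-atomic self-similar and self-conformal measures on $\mathbb R$ [RS].
* $\mu$ is *uniformly affinely non-concentrated* [Kh] if $\mu(B(x,r)\cap W^{(tr)})\le\omega(t)\mu(B(x,r))$ for all $x\in\operatorname{supp}\mu$, $0<r\le1$ and hyperplanes $W$, where $\omega(t)\to0$ as $t\to0$.

Rossi and Shmerkin [RS, §1] record the following problem:

> "it remains open whether all Ahlfors-David regular measures of positive exponent on the real line are $L^p$-improving."

To my knowledge, the best results for these classes concern the growth of dimension under convolution, or **$L^2$-flattening**:
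$$\text{for every }\varepsilon>0\text{ there is }n\text{ such that }\int_{|\xi|\le R}|\hat\mu|^{2n}\le C_\varepsilon R^\varepsilon\quad(R\ge1).$$
Every $L^p$-improving measure has this property. Flattening was proved

* by Rossi and Shmerkin [RS] for uniformly perfect measures on $\mathbb R$;
* by Khalil [Kh] for affinely non-concentrated measures on $\mathbb R^d$, also under a non-uniform hypothesis that we do not consider;
* by Algom and Khalil [AK] for images of self-similar measures on non-degenerate curves;
* by Algom and Orponen [AO] for uniformly perfect measures on planar $C^2$ graphs with positive curvature.

Algom and Khalil ask whether their theorem holds for Ahlfors regular measures. Algom and Orponen ask about curves in higher dimensions, about non-concentrated measures lifted to the paraboloid, and for a common generalization of their theorem and Khalil's.

### New results

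Adapting a term used for sets in [FW], call $\mu$ **uniformly non-flat** if there are $c\in(0,1)$ and $r_0\in(0,1]$ such that
$$\mu\big(B(x,r)\setminus W^{(cr)}\big)\ge c\,\mu(B(x,cr))\tag{1}$$
for all $x$, all $0<r\le r_0$ and all hyperplanes $W$. No doubling condition is assumed. By Lemma 9, this class contains the uniformly perfect measures on $\mathbb R$, the uniformly affinely non-concentrated measures, and the Ahlfors $s$-regular measures on $\mathbb R^d$ with $s>d-1$.

**Theorem 1.** *Let $\mu$ be a compactly supported, uniformly non-flat measure on $\mathbb R^m$. Let $F$ be a $C^\ell$ map from a neighbourhood of $\operatorname{supp}\mu$ to $\mathbb R^d$. Suppose that the vectors $\partial^\alpha F(x)$, $1\le|\alpha|\le\ell$, span $\mathbb R^d$ for each $x\in\operatorname{supp}\mu$. Then $F_*\mu$ is $L^p$-improving.*

*In particular, every uniformly perfect measure on $\mathbb R$, and every Ahlfors $s$-regular measure on $\mathbb R^d$ with $s>d-1$, is $L^p$-improving.*

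This solves the problem in [RS]. The threshold $d-1$ is sharp, because a measure on a hyperplane is never $L^p$-improving. The theorem also answers the questions from [AK, AO] listed above, with a stronger conclusion than flattening.

**Theorem 2.** *Let $f_i(x)=A_ix+b_i$ be finitely many invertible affine contractions of $\mathbb R^d$, and let $\mu=\sum_ip_i(f_i)_*\mu$ with all $p_i>0$. Then $\mu$ is $L^p$-improving if and only if it is not supported on a hyperplane.*

No separation, irreducibility or arithmetic assumption is needed.

The next theorem answers a scale-invariant form of Stein's question. Define the *blow-up* $\mu_{x,r}$ by normalizing $e^{-|y-x|/r}d\mu(y)$ and taking its image under $y\mapsto(y-x)/r$.

**Theorem 3.** *For any measure $\mu$ on $\mathbb R^d$ the following are equivalent. The constants are uniform over $x\in\mathbb R^d$, $0<r\le1$ and hyperplanes $W$.*

(a) *There is $\varepsilon>0$ with $\mu_{x,r}(W^{(\varepsilon)})\le1-\varepsilon$.*

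(b) *There are $C,\alpha>0$ with $\mu_{x,r}(W^{(t)})\le Ct^\alpha$ for all $t>0$.*

(c) *There are $C$ and $1<p<2$ with $\|\mu_{x,r}\|_{p\to2}\le C$.*

*These conditions imply that $\mu$ is $L^p$-improving.*

**Corollary 4.** *Let $\mu$ be any of the $L^p$-improving measures on $\mathbb R^d$ obtained above. There are $\tau\in(0,1)$ and $C$ such that:*

(i) $\int_{B(\xi_0,R)}|\hat\mu|^{2n}\le CR^{d\tau^n}$ *for all $n\ge1$, $R\ge1$ and $\xi_0\in\mathbb R^d$.*

(ii) *For $R\ge e^2$ and $0<t<1$, the set $\{|\xi|\le R:|\hat\mu(\xi)|\ge t\}$ has volume at most $C(\log R)^{C\log(1/t)}$.*

(iii) $d-\dim_2(\mu*\nu)\le\tau\,(d-\dim_2\nu)$ *for every compactly supported $\nu$, where $\dim_2$ is the $L^2$-dimension.*

The exponent in (i) cannot in general decay faster than exponentially in $n$ (Section 6). We do not determine optimal values of $p$.

### Method

The starting point is Wang's work on finite quantum groups [Wa]. He turns a spectral gap into an $L^p\to L^2$ bound by means of the Ricard–Xu convexity inequality. On free products, he plays an exponential gain in word length against an exponential loss in the comparison of norms.

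We construct a substitute for word length on $\mathbb R^d$: the number of scales at which a frequency is *non-resonant* for a randomly chosen piece of $\mu$. Lemma 6 gives the exponential gain. Lemmas 7 and 8 use convexity to control the loss.

The exclusion property in Lemma 6 is in the spirit of Dolgopyat's method as used in [DJ]. The induction in Lemma 8 is related to Christ's argument [Ch] and to lacunary sets of finite order [SS]. The passage from a convolution power of $\mu$ to $\mu$ itself follows Ritter [R2].

## 2. A general criterion

Fix $0<\sigma\le1$ and $0<\kappa\le1/2$. A **$(\sigma,\kappa)$-tree** is a rooted tree in which each vertex has a non-empty, at most countable set of children. Each vertex $v$ carries a measure $\mu_v$ on $\mathbb R^d$ and an inner-product norm $|\cdot|_v$, subject to three conditions.

* **(T1)** $\mu_v=\sum_wp(v,w)\mu_w$, where $w$ runs over the children of $v$ and $p(v,w)>0$.
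* **(T2)** $\kappa|\xi|_v\le|\xi|_w\le\frac12|\xi|_v$ for each child $w$ of $v$.
* **(T3)** $\sigma|\xi|_v^2\le1-|\hat\mu_v(\xi)|^2\le|\xi|_v^2$ whenever $|\xi|_v\le1$.

The upper bound in (T3) then holds for all $\xi$. The norms may become arbitrarily eccentric and may differ from branch to branch.

**Theorem 5.** *There is $p=p(d,\sigma,\kappa)\in(1,2)$ such that the root $o$ of every $(\sigma,\kappa)$-tree satisfies*
$$\|\mu_o\|_{p\to2}\le C_d\,\operatorname{vol}\{\xi:|\xi|_o\le1\}^{1/p-1/2}.$$

For an invertible linear map $A$ we have
$$\|A_*\nu\|_{p\to2}=|\det A|^{1/2-1/p}\|\nu\|_{p\to2}.\tag{2}$$
After a linear change of variables, we may therefore assume that $|\cdot|_o$ is the standard norm.

### 2.1. Resonant frequencies

Let $o=v_0,v_1,\dots$ be the random path with transition probabilities $p(v,w)$. Write $\mathbb E_k$ for conditional expectation given $v_0,\dots,v_k$, and put $|\cdot|_k=|\cdot|_{v_k}$.

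**Lemma 6.** *There are $\rho=\rho(\sigma,\kappa)\in(0,1)$ and open sets $H_k\subset\mathbb R^d$, with $H_k$ depending only on $v_k$, that have the following two properties. First,*
$$\text{no }\xi,\eta\in H_k\text{ satisfy }\kappa\le|\xi-\eta|_k\le1.\tag{3}$$
*Second, if $N_n(\xi)=\#\{0\le k<n:\xi\notin H_k\}$, then*
$$|\hat\mu_o(\xi)|^2\le\mathbb E\,\rho^{N_n(\xi)}\qquad\text{for all }\xi\text{ and }n.\tag{4}$$

*Proof.* By (T1), $\varphi_k(\xi)=\hat\mu_{v_k}(\xi)$ is a martingale bounded by $1$. Put $\Delta_j=\varphi_j-\varphi_{j-1}$ and
$$V_k(\xi)=\sum_{j>k}2^{k-j}\,\mathbb E_k|\Delta_j(\xi)|^2,\qquad U_k=|\varphi_k|^2+V_k.$$
These functions depend only on $v_k$ and are continuous in $\xi$. Orthogonality of martingale differences gives
$$U_k\le1,\qquad\mathbb E_kU_{k+1}=|\varphi_k|^2+2V_k=U_k+V_k.\tag{5}$$
Set $\beta=\sigma\kappa/4$ and define the resonant set
$$H_k=\{\xi:V_k(\xi)<\beta^2|\varphi_k(\xi)|^2\}.$$

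*Proof of (4).* If $\xi\notin H_k$, then $U_k(\xi)\le2\beta^{-2}V_k(\xi)$, so (5) gives
$$\mathbb E_kU_{k+1}(\xi)\ge(1+\beta^2/2)\,U_k(\xi).$$
For $\xi\in H_k$ we still have $\mathbb E_kU_{k+1}(\xi)\ge U_k(\xi)$. Take $\rho=(1+\beta^2/2)^{-1}$. Since $N_{k+1}(\xi)$ is determined by $v_0,\dots,v_k$, the sequence $\rho^{N_k(\xi)}U_k(\xi)$ is a submartingale. Now (4) follows from $|\hat\mu_o|^2\le U_0$ and $U_n\le1$.

*Proof of (3).* For any $\xi$ and $\zeta$,
$$|\varphi_n(\xi+\zeta)-\varphi_n(\xi)\varphi_n(\zeta)|=\Big|\int e^{-i\xi\cdot x}\big(e^{-i\zeta\cdot x}-\varphi_n(\zeta)\big)d\mu_{v_n}\Big|\le\big(1-|\varphi_n(\zeta)|^2\big)^{1/2}\le2^{-n}|\zeta|_0.$$
The martingale property gives
$$\mathbb E_k[\varphi_n(\xi)\varphi_n(\zeta)]=\varphi_k(\xi)\varphi_k(\zeta)+\sum_{k<j\le n}\mathbb E_k[\Delta_j(\xi)\Delta_j(\zeta)].$$
Letting $n\to\infty$, we obtain
$$\varphi_k(\xi+\zeta)=\varphi_k(\xi)\varphi_k(\zeta)+\sum_{j>k}\mathbb E_k[\Delta_j(\xi)\Delta_j(\zeta)].\tag{6}$$
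By (T2) and (T3), for $j>k$,
$$\mathbb E_k|\Delta_j(\zeta)|^2\le\mathbb E_k\big(1-|\varphi_{j-1}(\zeta)|^2\big)\le4^{k+1-j}|\zeta|_k^2.$$
Hence $\sum_{j>k}2^{j-k}\mathbb E_k|\Delta_j(\zeta)|^2\le4|\zeta|_k^2$. Applying Cauchy–Schwarz in (6) yields
$$|\varphi_k(\xi+\zeta)|\le|\varphi_k(\xi)|\,|\varphi_k(\zeta)|+2|\zeta|_kV_k(\xi)^{1/2}.$$

Suppose now that $\xi\in H_k$ and that $\zeta=\eta-\xi$ satisfies $\kappa\le|\zeta|_k\le1$. By (T3), $|\varphi_k(\zeta)|\le1-\sigma|\zeta|_k^2/2$. Therefore
$$|\varphi_k(\eta)|<|\varphi_k(\xi)|\Big(1-\frac\sigma2|\zeta|_k^2+\frac{\sigma\kappa}2|\zeta|_k\Big)\le|\varphi_k(\xi)|.$$
If $\eta$ also belonged to $H_k$, symmetry would give $|\varphi_k(\xi)|<|\varphi_k(\eta)|$, a contradiction. ∎

### 2.2. The convexity argument

In this subsection the path is fixed, so the norms $|\cdot|_k$ and the sets $H_k$ are deterministic.

We use the commutative case of the Ricard–Xu inequality [RX, Theorem 1]. If $\mathcal E$ is the conditional expectation onto a $\sigma$-finite sub-$\sigma$-algebra of a measure space and $1<p\le2$, then
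$$\|\mathcal EG\|_p^2+(p-1)\|G-\mathcal EG\|_p^2\le\|G\|_p^2.\tag{7}$$

**Lemma 7.** *For every Schwartz function $f$ and every $\zeta\in\mathbb R^d$, there are Schwartz functions $f_k$, $k\ge0$, such that*
$$\sum_k\|f_k\|_{3/2}^2\le2\|f\|_{3/2}^2,\qquad|\hat f_k(\xi)|\ge\frac{\kappa^2}3|\hat f(\xi)|\quad\text{when }\kappa\le|\xi-\zeta|_k\le1.$$

*Proof.* By modulation we may assume $\zeta=0$.

Let $\gamma$ be a symmetric measure. Apply (7) to $G(x,y)=g(x-y)$ with respect to $dx\,d\gamma(y)$, where $\mathcal E$ is integration in $y$. Then $\|G\|_p=\|g\|_p$ and $\mathcal EG=\gamma*g$. Translation in $x$ and Jensen's inequality give
$$\|G-\mathcal EG\|_p^p=\iint|g(x)-(\gamma*g)(x+y)|^p\,d\gamma(y)\,dx\ge\|g-\gamma*\gamma*g\|_p^p.$$
With $p=3/2$, this shows that
$$\|g-\gamma*\gamma*g\|_{3/2}^2\le2\big(\|g\|_{3/2}^2-\|\gamma*g\|_{3/2}^2\big).\tag{8}$$

Define $g_k$ by $\hat g_k(\xi)=e^{-|\xi|_k^2}\hat f(\xi)$, so that $\|g_k\|_{3/2}\le\|f\|_{3/2}$. The quadratic form $q_k(\xi)=|\xi|_k^2-|\xi|_{k+1}^2$ is at least $\frac34|\xi|_k^2$. Thus $e^{-q_k}$ is the Fourier transform of a centred Gaussian measure $\gamma_k$, and $g_k=\gamma_k*g_{k+1}$.

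Put $f_k=g_{k+1}-\gamma_k*\gamma_k*g_{k+1}$. The bounds (8) telescope and give the first assertion. If $\kappa\le|\xi|_k\le1$, the multiplier taking $f$ to $f_k$ satisfies
$$e^{-|\xi|_{k+1}^2}\big(1-e^{-2q_k(\xi)}\big)\ge e^{-1/4}\big(1-e^{-\kappa^2}\big)\ge\kappa^2/3.$$
This gives the second assertion. ∎

By the Hausdorff–Young and Hölder inequalities, there is $A=A(d)$ such that
$$\int_{B(\zeta,1)}|\hat f|^2\le A\|f\|_{3/2}^2\qquad\text{for all }\zeta.\tag{9}$$
The unit ball of any norm on $\mathbb R^d$ can be covered by at most $L=(5/\kappa)^d$ balls of radius $\kappa/2$ in that norm. Put $\theta=\kappa^4/(36L)$.

**Lemma 8.** *If a Borel set $S$ has $|\cdot|_n$-diameter at most $\kappa$, then every Schwartz function $f$ satisfies*
$$\int_S\theta^{N_n(\xi)}|\hat f(\xi)|^2d\xi\le2A\|f\|_{3/2}^2.$$

*Proof.* We use strong induction on $n$. The case $n=0$ follows from (9).

Let $n\ge1$ and $S\ne\emptyset$. For $\xi\in S$, let $h(\xi)$ be the least $k\in\{0,\dots,n\}$ such that $\xi\in H_j$ for all $k\le j<n$. Choose $\zeta\in S$ minimizing $h$. The set $S$ is covered by $B(\zeta,\kappa)$ and the sets
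$$S_k=\{\xi\in S:|\xi-\zeta|_{k+1}\le\kappa<|\xi-\zeta|_k\},\qquad0\le k<n.$$

Let $\xi\in S_k$. By (T2), $\kappa<|\xi-\zeta|_k\le1$. If $h(\xi)\le k$, then also $h(\zeta)\le k$, so both points lie in $H_k$. This contradicts (3). Hence $\xi\notin H_j$ for some $k\le j<n$, and so
$$N_n(\xi)\ge N_k(\xi)+1\qquad(\xi\in S_k).$$

Take the functions $f_k$ from Lemma 7 for this $\zeta$. Cover $S_k$ by at most $L$ sets of $|\cdot|_k$-diameter at most $\kappa$, and apply the induction hypothesis to $f_k$ on each of them. This gives
$$\int_{S_k}\theta^{N_n}|\hat f|^2\le\frac{9\theta}{\kappa^4}\int_{S_k}\theta^{N_k}|\hat f_k|^2\le\frac{18\theta LA}{\kappa^4}\|f_k\|_{3/2}^2=\frac A2\|f_k\|_{3/2}^2.$$
By Lemma 7, the sum over $k$ is at most $A\|f\|_{3/2}^2$. By (9), the ball $B(\zeta,\kappa)$ contributes at most the same amount. ∎

### 2.3. Proof of Theorem 5

Choose an integer $M\ge2$ with $\rho^M\le\theta$. By (4) and Jensen's inequality, $|\hat\mu_o|^{2M}\le\mathbb E\,\theta^{N_n}$.

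For every path, the standard ball $B(0,2^{n-1}\kappa)$ has $|\cdot|_n$-diameter at most $\kappa$. Apply Lemma 8 to this ball, take expectations, and let $n\to\infty$. We get
$$\int|\hat\mu_o|^{2M}|\hat f|^2\le2A\|f\|_{3/2}^2.$$

Consider the analytic family $T_zf=\mathbf 1_{\{\hat\mu_o\ne0\}}|\hat\mu_o|^{Mz}\hat f$ on the strip $0\le\operatorname{Re}z\le1$. It is bounded from $L^2$ to $L^2$ throughout the strip, and from $L^{3/2}$ to $L^2$ when $\operatorname{Re}z=1$. Both bounds depend only on $d$. Stein's interpolation theorem at $z=1/M$ and Plancherel's theorem give
$$\|\mu_o\|_{p\to2}\le C_d,\qquad\frac1p=\frac12+\frac1{6M}.\qquad∎$$

### 2.4. Checking (T3)

If $X,X'$ are independent with law $\mu_v$, then
$$1-|\hat\mu_v(\xi)|^2=\mathbb E\big[1-\cos(\xi\cdot(X-X'))\big]\le\operatorname{Var}(\xi\cdot X).\tag{10}$$
Also $1-\cos t\ge t^2/4$ for $|t|\le1$. Hence (T3) holds provided that, for all $\xi$,
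$$|\xi\cdot(X-X')|\le|\xi|_v\ \text{ almost surely},\qquad\operatorname{Var}(\xi\cdot X)\ge2\sigma|\xi|_v^2.\tag{11}$$

## 3. Self-affine measures

We first record a standard necessary condition. For every measure $\nu$ and $1<p<2$,
$$\nu\big(B(x,1)\cap W^{(t)}\big)\le C_d\,\|\nu\|_{p\to2}\,t^{1/p-1/2}.\tag{12}$$
Indeed, the set on the left lies in a translate $z+Q$ of a centred box $Q$ with sides $2t,2,\dots,2$. On $z+Q$ we have $\nu*\mathbf 1_{2Q}\ge\nu(z+Q)$. Thus $\nu(z+Q)|Q|^{1/2}\le\|\nu\|_{p\to2}|2Q|^{1/p}$, which gives (12).

**Proof of Theorem 2.** By (12), an $L^p$-improving measure gives zero mass to every hyperplane.

Conversely, suppose that $\mu$ is not supported on a hyperplane. Then the least eigenvalue $\lambda$ of its covariance matrix is positive. Let $D=\operatorname{diam}\operatorname{supp}\mu$.

For a word $v=i_1\cdots i_k$, write $f_v=f_{i_1}\circ\cdots\circ f_{i_k}$ and $A_v=A_{i_1}\cdots A_{i_k}$. Choose $n$ such that $\|A_u\|\le1/2$ for all words $u$ of length $n$. Take as vertices the words whose length is divisible by $n$. The children of $v$ are the words $vu$ with $|u|=n$. Put
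$$\mu_v=(f_v)_*\mu,\qquad|\xi|_v=D\,|A_v^{\mathsf T}\xi|.$$

Self-affinity gives (T1). Since $A_{vu}^{\mathsf T}=A_u^{\mathsf T}A_v^{\mathsf T}$, condition (T2) holds with $\kappa=\min_{|u|=n}\|A_u^{-1}\|^{-1}$. Finally, (11) holds with $\sigma=\lambda/(2D^2)$. Theorem 5 applies. ∎

## 4. Uniformly non-flat measures and their images

**Lemma 9.** *Uniformly perfect measures on $\mathbb R$, uniformly affinely non-concentrated measures, and Ahlfors $s$-regular measures on $\mathbb R^d$ with $s>d-1$ are uniformly non-flat.*

*Proof.* Let $\mu$ be uniformly perfect. Take $2r_0<\operatorname{diam}\operatorname{supp}\mu$ and $c=\min(1/(3D),1-b)$. A hyperplane is a point $w$. If $|w-x|>2cr$, then $B(x,cr)$ misses $W^{(cr)}$, and (1) is clear. Otherwise $W^{(cr)}\subset B(x,r/D)$, so the left side of (1) is at least $(1-b)\mu(B(x,r))$.

Let $\mu$ be uniformly affinely non-concentrated, and take $c\le1/4$ with $\omega(2c)\le1/2$. We may assume that $B(x,cr)$ contains a point $y\in\operatorname{supp}\mu$. Then
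$$B(x,cr)\subset B(y,r/2)\subset B(x,r),$$
and at least half the mass of the middle ball lies outside $W^{(cr)}$. This gives (1).

Finally, for $t<1/2$ the set $B(x,r)\cap W^{(tr)}$ is covered by $O(t^{1-d})$ balls of radius $tr$. So an Ahlfors $s$-regular measure with $s>d-1$ is uniformly affinely non-concentrated, with $\omega(t)=O(t^{s-d+1})$. ∎

Restricting $\mu$ to a cube can destroy non-flatness. We decompose it instead with a Markov chain built from the Metropolis rule.

**Lemma 10.** *Let $\mu$ on $\mathbb R^m$ be compactly supported and satisfy (1). There are $a>0$ and $\delta\in(0,1/2)$, depending only on $m$ and $c$, with the following property.*

*For each $0<r\le r_0$, the measure $\mu$ is a finite convex combination of the roots of trees of measures $(\nu_v)$ satisfying (T1). All $\nu_v$ are supported in $\operatorname{supp}\mu$. If $v$ has depth $k$ and $r_k=\delta^kr$, then*
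$$\operatorname{diam}\operatorname{supp}\nu_v\le r_k,\qquad\operatorname{Var}_{\nu_v}(u\cdot x)\ge a\,r_k^2|u|^2\quad(u\in\mathbb R^m).\tag{13}$$

*Proof.* Put $\delta=c/16$ and $h_k=r_k/9$. Take a grid of half-open cubes of diameter $ch_k/4$, and let $\mathcal Q_k$ consist of those with positive $\mu$-mass. Two cubes of $\mathcal Q_k$ are *neighbours* if their distance is at most $h_k$. Each cube has at most $J=J(m,c)$ neighbours, itself included.

For distinct neighbours, set
$$P_k(Q,Q')=J^{-1}\min\{1,\mu(Q')/\mu(Q)\}.$$
Set $P_k(Q,Q')=0$ for non-neighbours, and choose $P_k(Q,Q)$ so that each row sums to $1$. Then $P_k(Q,Q)\ge1/J$, and $\mu(Q)P_k(Q,Q')$ is symmetric in $Q$ and $Q'$.

Let $X_0$ have law $\mu$. Given $X_0,\dots,X_k$, let $Q_k\in\mathcal Q_k$ be the cube containing $X_k$. Choose $Q'$ with probability $P_k(Q_k,Q')$, and sample $X_{k+1}$ from the normalized restriction of $\mu$ to $Q'$. By the symmetry just noted, every $X_k$ has law $\mu$.

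Since $|X_{k+1}-X_k|\le2h_k$, the limit $X=\lim X_k$ exists. It has law $\mu$ and satisfies $|X-X_k|\le4h_k$.

The vertices of depth $k$ are the values $v$ of $(Q_0,\dots,Q_k)$ that have positive probability. Let $\nu_v$ be the conditional law of $X$ given $v$. Then (T1) holds, and
$$\operatorname{diam}\operatorname{supp}\nu_v\le8h_k+ch_k/4\le r_k.$$

Fix $v$, its last cube $Q$, a point $x\in Q$ and a hyperplane $W$. By (1), the set $B(x,h_k)\setminus W^{(ch_k)}$ has mass at least $c\mu(Q)$. So it meets a neighbour $Q'$ of $Q$ with $\mu(Q')\ge c\mu(Q)/J$. Given $v$, the event $X_{k+1}\in Q'$ has probability at least $c/J^2$. On this event,
$$\operatorname{dist}(X,W)\ge ch_k-ch_k/4-4h_{k+1}=ch_k/2.$$
Take $W$ orthogonal to $u$ and through the mean of $\nu_v$. This gives (13) with $a=c^3/(18J)^2$. ∎

For a $C^\ell$ function $g$, write
$$[g]_{x,t}=\Big(\sum_{1\le|\alpha|\le\ell}t^{2|\alpha|}|\partial^\alpha g(x)|^2\Big)^{1/2}.$$

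**Lemma 11.** *In the setting of Lemma 10, there is $a'=a'(m,c,\ell)>0$ such that*
$$\operatorname{Var}_{\nu_v}(P)\ge a'[P]_{x,r_k}^2$$
*for every vertex $v$ of depth $k$, every $x\in\operatorname{supp}\nu_v$ and every real polynomial $P$ of degree at most $\ell$.*

*Proof.* We use induction on the degree $j\le\ell$. The case $j\le1$ is (13). Let $j\ge2$. After translating and rescaling, we may assume that $x=0$, $r_k=1$ and $[P]_{0,1}=1$. Then $\operatorname{supp}\nu_v\subset B(0,1)$. All constants below depend only on $m$, $c$ and $\ell$.

If $R$ has degree less than $j$, the induction hypothesis gives $[R]_{0,1}\le C\|R\|_{L^2(\nu_v)}$. Also $|R(0)|\le\|R\|_{L^2(\nu_v)}+C[R]_{0,1}$. So every coefficient of $R$ is $O(\|R\|_{L^2(\nu_v)})$. Applying this to the partial derivatives of $P$ gives
$$\int|\nabla P|^2d\nu_v\ge b$$
for a constant $b>0$.

Let $w$ be a descendant $n$ generations below $v$. Put $t=\delta^n$ and take $y\in\operatorname{supp}\nu_w$. On $\operatorname{supp}\nu_w$, the polynomial $P$ differs by $O(t^2)$ from its affine Taylor polynomial at $y$. By (13),
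$$\operatorname{Var}_{\nu_w}(P)\ge\tfrac12at^2|\nabla P(y)|^2-Ct^4.$$
Integrate in $y$ against $\nu_w$ and average over $w$. The variance under a mixture is at least the average of the variances, so
$$\operatorname{Var}_{\nu_v}(P)\ge\tfrac12abt^2-Ct^4.$$
Fixing $n$ with $Ct^2\le ab/4$ completes the induction. ∎

**Proof of Theorem 1.** Write $g_\xi=\xi\cdot F$. By the spanning hypothesis and compactness, there is $c_F>0$ such that
$$[g_\xi]_{x,t}\ge c_Ft^\ell|\xi|\qquad(x\in\operatorname{supp}\mu,\ 0<t\le1).$$
On $B(x,t)$, the function $g_\xi$ differs from its Taylor polynomial of degree $\ell$ at $x$ by $o(t^\ell)|\xi|$ as $t\to0$, uniformly in $x\in\operatorname{supp}\mu$. This error is therefore $o([g_\xi]_{x,t})$.

Apply Lemma 10 with $r$ sufficiently small. The constant in Lemma 11 does not depend on $r$. Hence there is $K\ge1$ such that
$$K^{-1}[g_\xi]_{x,r_k}\le\operatorname{Var}_{\nu_v}(g_\xi)^{1/2}\le\sup_{y,z\in\operatorname{supp}\nu_v}|g_\xi(y)-g_\xi(z)|\le K[g_\xi]_{x,r_k}\tag{14}$$
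for all $\xi$, all vertices $v$ of depth $k$ and all $x\in\operatorname{supp}\nu_v$.

Define
$$\mu_v=F_*\nu_v,\qquad|\xi|_v=K^2\operatorname{Var}_{\nu_v}(g_\xi)^{1/2}.$$
By (14), $|\cdot|_v$ is an inner-product norm and (11) holds with $\sigma=K^{-4}/2$.

If $w$ lies $n$ generations below $v$, apply (14) to both vertices at the same point $x\in\operatorname{supp}\nu_w\subset\operatorname{supp}\nu_v$. This gives
$$K^{-2}\delta^{n\ell}|\xi|_v\le|\xi|_w\le K^2\delta^n|\xi|_v.$$
Fix $n$ with $K^2\delta^n\le1/2$ and keep only the generations divisible by $n$. We obtain $(\sigma,\kappa)$-trees with $\kappa=K^{-2}\delta^{n\ell}$.

The measure $F_*\mu$ is a finite convex combination of their roots, so it is $L^p$-improving by Theorem 5. The last assertion of Theorem 1 follows from Lemma 9, with $F$ the identity. ∎

## 5. The scale-invariant characterization

Call a positive function $\psi$ *$K$-regular* if $\log\psi$ is $K$-Lipschitz. A convergent sum of $K$-regular functions is $K$-regular. If $\psi$ is $1/(2r)$-regular, then
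$$\psi(y)\asymp r^{-d}\int\psi(x)e^{-|y-x|/r}dx\asymp r^{-d}\int_{B(y,r)}\psi(x)\,dx,\tag{15}$$
with constants depending only on $d$.

The next lemma localizes an arbitrary measure using regular weights.

**Lemma 12.** *For every measure $\nu$ on $\mathbb R^d$ and every $s>0$, there are a set $Y\subset s\mathbb Z^d$ and $4/s$-regular functions $\chi_y$, $y\in Y$, such that*
$$\sum_{y\in Y}\chi_y=1,\qquad\int|x-y|^2\chi_y(x)\,d\nu(x)\le C_ds^2\int\chi_y\,d\nu.$$

*Proof.* We may assume $s=1$. Put $b(u)=\nu(u+[0,1)^d)$ for $u\in\mathbb Z^d$. For each $z\in\mathbb Z^d$, let $\pi(z)$ maximize $u\mapsto b(u)e^{-|u-z|}$. Choose $\pi(z)=z$ whenever $z$ is a maximizer. Let $Y$ be the range of $\pi$.

If $\pi(z)=y$, then $b(y)>0$ and
$$b(u)\le b(y)e^{|u-z|-|z-y|}\le b(y)e^{|u-y|}\qquad(u\in\mathbb Z^d).\tag{16}$$
In particular, $\pi(y)=y$.

Define
$$h_z(x)=\frac{e^{-2|x-z|}}{\sum_{z'\in\mathbb Z^d}e^{-2|x-z'|}},\qquad\chi_y=\sum_{z:\,\pi(z)=y}h_z.$$
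The denominator is $2$-regular and comparable to $1$. So the $\chi_y$ are $4$-regular and sum to $1$. Since $\chi_y\ge h_y$, we have $\int\chi_y\,d\nu\ge c_db(y)$. On the other hand, the first inequality in (16) gives
$$\int|x-y|^2\chi_y\,d\nu\le C_d\,b(y)\sum_{z,u\in\mathbb Z^d}(1+|u-y|)^2e^{-|u-z|-|z-y|}\le C_d'\,b(y).\qquad∎$$

**Proof of Theorem 3.** Clearly (b) implies (a).

*(c) implies (b).* Put $\alpha=1/p-1/2$. Applying (12) to $\mu_{x,r}$ gives
$$\mu\big(B(x,r)\cap W^{(tr)}\big)\le Ct^\alpha\int e^{-|y-x|/r}d\mu(y).$$
Multiply by $\psi(x)=e^{-|x-z|/(2r)}$ and integrate in $x$. By (15),
$$\int_{W^{(tr)}}\psi\,d\mu\le C't^\alpha\int\psi\,d\mu.$$
This is (b) for the blow-up $\mu_{z,2r}$.

*(a) implies (c).* Condition (a) says that
$$\int_{\mathbb R^d\setminus W^{(\varepsilon r)}}e^{-|y-x|/r}d\mu(y)\ge\varepsilon\int e^{-|y-x|/r}d\mu(y).$$
Let $\psi$ be bounded and $1/(2r)$-regular, with $r\le1$. Integrating against $\psi(x)\,dx$ and using (15), we get
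$$\int_{\mathbb R^d\setminus W^{(\varepsilon r)}}\psi\,d\mu\ge c_d\,\varepsilon\int\psi\,d\mu.\tag{17}$$

Fix $x$ and $r\le1$, and put $s_k=2^{-k}r$. Let $\nu$ be the normalization of $e^{-|y-x|/r}d\mu(y)$. Apply Lemma 12 to $\nu$ at scale $s_0$, and take the normalized pieces as roots. Obtain the children of a vertex of depth $k-1$ by applying Lemma 12 to its measure at scale $s_k$. Then (T1) holds.

A measure $\mu_v$ of depth $k$ is the normalization of $\psi\mu$, where $\psi$ is bounded and $\log\psi$ has Lipschitz constant at most
$$\frac1r+\sum_{j=0}^k\frac4{s_j}\le\frac8{s_k}.$$
Let $X,X'$ be independent with law $\mu_v$. Lemma 12 gives $\mathbb E|X-X'|^2\le2C_ds_k^2$. Conditioning on $X'$ and using (17) at scale $s_k/16$ gives
$$\mathbb P\big(|\xi\cdot(X-X')|\ge\varepsilon s_k|\xi|/16\big)\ge c_d\varepsilon.$$

Choose $D=D(d,\varepsilon)$ with $D^2\ge C_d$ and $2C_d/D^2\le c_d\varepsilon/2$. Put $|\xi|_v=Ds_k|\xi|$. Then (T2) holds with $\kappa=1/2$, and (10) gives the upper bound in (T3). By Chebyshev's inequality, with probability at least $c_d\varepsilon/2$ we have
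$$\frac{\varepsilon}{16D}|\xi|_v\le|\xi\cdot(X-X')|\le|\xi|_v.$$
The identity in (10) now gives the lower bound in (T3), with $\sigma=\frac{c_d\varepsilon}8\big(\frac\varepsilon{16D}\big)^2$.

By Theorem 5, every root has $L^p\to L^2$ norm at most $Cr^{-d(1/p-1/2)}$, where $C$ and $p<2$ depend only on $d$ and $\varepsilon$. The same bound holds for their convex combination $\nu$. Rescaling by (2) proves (c).

Finally, $\int e^{-|y-x|}dx$ does not depend on $y$, so $\mu$ is an average of translates of the measures $\mu_{x,1}$. By (c) and Minkowski's inequality, $\mu$ is $L^p$-improving. ∎

## 6. Quantitative flattening

**Proof of Corollary 4.** Suppose that $\|\mu\|_{p\to2}\le K$ with $K\ge1$ and $1<p<2$. Put $\tau=2(1-1/p)\in(0,1)$, and define $p_n$ by $1-1/p_n=\tau^n/2$.

(i) Interpolation with $\|\mu\|_{1\to1}=1$ gives $\|\mu\|_{p_{n+1}\to p_n}\le K^{\tau^n}$. Since $p_0=2$,
$$\|\mu^{*n}\|_{p_n\to2}\le K^{1/(1-\tau)}.$$
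Test this on the function $f$ with $\hat f(\xi)=e^{-|\xi-\xi_0|^2/R^2}$. We have $\|f\|_1=1$ and $\|f\|_\infty\le R^d$, so $\|f\|_{p_n}^2\le R^{d\tau^n}$. Plancherel's theorem gives (i).

(ii) By (i), the volume in question is at most $Ct^{-2n}R^{d\tau^n}$. Take $n=\lceil\log\log R/\log(1/\tau)\rceil$, for which $R^{d\tau^n}\le e^d$.

(iii) Let $\nu_h$ be the convolution of $\nu$ with the normalized indicator of $B(0,h)$. Recall that
$$d-\dim_2\nu=\limsup_{h\to0}\frac{\log\|\nu_h\|_2^2}{\log(1/h)}.$$
Since $\|\nu_h\|_1=1$, Hölder's inequality gives $\|(\mu*\nu)_h\|_2\le K\|\nu_h\|_p\le K\|\nu_h\|_2^\tau$. This proves (iii). ∎

**Sharpness of the exponential rate.** For the middle-third Cantor measure, $|\hat\mu(\xi)|=\prod_{j\ge1}|\cos(3^{-j}\xi)|$. Let $k=\sum_{i\in I}3^i$ with $I\subset\{0,\dots,N-1\}$. The fractional parts of $3^{-j}k$, $j\ge1$, lie in $[0,\frac16]\cup[\frac13,\frac12]$ and sum to $|I|/2$. On that set, $|\cos2\pi x|\ge e^{-Cx}$.

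Hence $|\hat\mu(2\pi k)|\ge c^{|I|}$ for an absolute constant $c\in(0,1)$. Since $\hat\mu$ is $1$-Lipschitz, summing over $I$ gives
$$\int_{|\xi|\le2\pi3^N}|\hat\mu|^{2n}\ge4^{-n}(1+c^{2n+1})^N.$$
So the exponent of $R$ in (i) must be at least $\log_3(1+c^{2n+1})$.
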